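\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Unsolvability of the index problem for nonlocal boundary value problems associated with actions of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Laplace equation on the cylinder $\TT^d\times[0,1]$ with a differential boundary condition containing shifts by automorphisms of the torus. Given a Diophantine equation with a parameter, we construct a family of such problems, with rational data and invertible trajectory symbols, whose index is the number of integer solutions of the equation. We deduce that, for a fixed action of the free group of rank two, no algorithm computes the index of a Fredholm problem and no algorithm recognizes the Fredholm problems. If the shifts generate an amenable group, the index is computable.
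\end{abstract}

\section{Introduction}

The purpose of this paper is to show that the index problem for Fredholm boundary value problems with shifts is unsolvable if the acting group is arbitrary.

The index of an elliptic operator is determined by its principal symbol, and Gelfand~\cite{Gel} asked for a rule that recovers the index from the symbol. Such rules were found by Atiyah and Singer~\cite{AtSi} on closed manifolds, and by Boutet de Monvel~\cite{Bout} and Fedosov~\cite{Fds} for boundary value problems. They are effective. The index is an integral of an expression in the symbol and its inverse, and it suffices to evaluate this integral with an error less than $1/2$.

The same question has long been studied for operators $\sum_\gamma D_\gamma T_\gamma$, where the $D_\gamma$ are pseudodifferential operators or boundary value problems and the $T_\gamma$ are shifts by the elements of a group $\Gamma$ (see~\cite{AnLe,ABL} and the survey~\cite{SaSt}). For isometric actions of groups of polynomial growth, index formulas were obtained by Nazaikinskii, Savin and Sternin~\cite{NSS} on closed manifolds and by Boltachev and Savin~\cite{BoSa} on manifolds with boundary. Much work has gone into removing these hypotheses. Perrot and Rodsphon~\cite{PeRo} computed the contribution of the identity element for arbitrary groups of diffeomorphisms. Savin and Schrohe~\cite{SaSc} related localized analytic and algebraic indices. For problems with boundary, see also~\cite{BoSa2,ESS}.

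These results assume that the symbol is invertible in an algebra chosen in advance, such as the algebraic, smooth or maximal crossed product. For a topologically free action of an amenable group, invertibility in the $C^*$-crossed product is equivalent to the Fredholm property and to the invertibility of the trajectory symbols~\cite{AnLe,ABL}. For a nonamenable group, invertibility in the maximal crossed product is only sufficient~\cite{SSS}, and invertibility of the trajectory symbols is only necessary. Two basic questions therefore remain. Which problems are Fredholm? What is the index of a Fredholm problem?

In the present paper, we prove that neither question has an effective answer. We use the problems
\begin{equation}\label{eq-intro}
\Delta u=f\ \text{ on }\TT^d\times[0,1],\qquad u|_{y=1}=g,\qquad
(1-\Delta_x)^{m/2}u|_{y=0}+e^{ikx_1}Ce^{-ikx_1}Bu=h .
\end{equation}
Here $u(x,y)$ is a scalar function, $k$ is an integer, and $m$ is even. The operator $C$ is a finite rational combination of shifts, and $B$ is a differential boundary operator with shifts whose coefficients are trigonometric polynomials over $\QQ(i)$. The shifts belong to a free subgroup of rank two in $SL_d(\ZZ)$. For every integer polynomial $P$ we choose these data, independently of $k$, so that \eqref{eq-intro} is always solvable and
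$$
\dim\ker\eqref{eq-intro}=\#\{z\in\ZZ^{n-1}: P(k,z)=0\}.
$$
For a suitable $P$, all the problems \eqref{eq-intro} are Fredholm, and the $k$th problem has index zero exactly when the $k$th Turing machine does not halt. The trajectory symbols stay within $1/2$ of the identity, so their inverses are given by Neumann series. Thus no formula that can be evaluated from the symbol and its inverse gives the index of all Fredholm problems. In the opposite direction, we show that the index is computable if the shifts generate an amenable group.

There is no conflict with the formulas cited above, since their ellipticity conditions are stronger than the Fredholm property. Our actions are not isometric, and $d$ is large. We leave open the case of isometric actions of nonamenable groups.

Let us mention the closest earlier work. Hilbert's tenth problem has been used before to prove undecidability for differential equations~\cite{DeLi}. The simplest instance is the operator $P(-i\partial_x)$ on a torus, whose kernel counts the integer zeros of $P$. That operator has index zero whenever it is Fredholm. The spectral gap is undecidable for lattice Hamiltonians~\cite{CPW}. Computability of norms in group algebras is studied in~\cite{FNT}, and our treatment of amenable groups is in the same spirit. The use of affine groups acting on residue classes to obtain uniform spectral gaps goes back to Margulis~\cite{Mar}. The use of the resulting Kazhdan projections as obstructions in index theory is due to Higson, Lafforgue and Skandalis~\cite{HLS} (see also~\cite{DrNo}). The new point is that such projections, combined with pseudodifferential cutoffs, can test whether two integer vectors are collinear, uniformly in the size of the vectors. We know of no earlier undecidability result for the index of operators with shifts.

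The paper is organized as follows. In Sec.~2, we describe operators with shifts on the torus. In Sec.~3, we introduce the boundary value problems and reduce them to the boundary. Sec.~4 deals with Kazhdan projections. Sec.~5 contains the main construction, which assigns an operator to a polynomial. The index theorem and its consequences are stated in Sec.~6. They are proved in Sec.~8, after an arithmetic result in Sec.~7. Amenable groups are treated in Sec.~9.

\section{Algebra of operators with shifts on the torus}

Let $\TT^d=\RR^d/2\pi\ZZ^d$. We identify $L^2(\TT^d)$ with $\ell^2(\ZZ^d)$ by means of the basis $e_\xi=e^{i\langle\xi,x\rangle}$. A function $f$ on $\ZZ^d$ defines the operator $f(D)e_\xi=f(\xi)e_\xi$, which we often denote simply by $f$. We write $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$.

\paragraph{Shift operators.}
For $\gamma\in SL_d(\ZZ)$, the shift $T_\gamma u(x)=u(\gamma^{-1}x)$ is unitary and takes $e_\xi$ to $e_{\gamma^*\xi}$, where $\gamma^*=(\gamma^t)^{-1}$. Given a subgroup $\Gamma\subset SL_d(\ZZ)$, let $G(\Gamma)$ be the group of affine maps $g\xi=\gamma^*\xi+p$, where $\gamma\in\Gamma$ and $p\in\ZZ^d$. For such a map we set
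$$
U_g=e^{i\langle p,x\rangle}T_\gamma,\qquad\text{so that}\quad U_ge_\xi=e_{g\xi}.
$$

Let $\cC$ be the algebra of continuous functions on the radial compactification $\ZZ^d\cup S^{d-1}$. It has the ideal $c_0(\ZZ^d)$ with quotient $C(S^{d-1})$, and it is invariant under $G(\Gamma)$. Every continuous function on $\RR^d\setminus0$ that is homogeneous of degree zero defines an element of $\cC$, whatever value is assigned to it at $0$. The closed linear span
$$
\cA(\Gamma)=\overline{\operatorname{span}}\,\{U_gf(D):g\in G(\Gamma),\ f\in\cC\}
$$
is a unital $C^*$-algebra.

\paragraph{Symbols.}
Let $W=\sum_\gamma D_\gamma T_\gamma$ be a finite sum with classical pseudodifferential coefficients of order zero. Its symbol $\sigma(W)=\{\sigma(D_\gamma)\}$ is regarded as an element of the reduced crossed product $C(S^*\TT^d)\rtimes_r\Gamma$. The symbol map is multiplicative. The norm $\|\sigma(W)\|_r$ is the supremum of the norms of the \emph{trajectory symbols}, which act on $\ell^2(\Gamma)$ by
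$$
\bigl(\sigma(W)(\omega)\phi\bigr)(\beta)=\sum_\gamma\sigma(D_\gamma)(\beta\omega)\,\phi(\gamma^{-1}\beta),\qquad \omega\in S^*\TT^d .
$$
The fixed point set of a nontrivial automorphism of $\TT^d$ is nowhere dense, so the action is topologically free. Hence the following theorem applies. It is used only in Sec.~9.

\begin{theorem}[\cite{AnLe,ABL}]\label{th-AL}
If $\Gamma$ is amenable, then $W$ is Fredholm if and only if $\sigma(W)$ is invertible.
\end{theorem}

\section{$\Gamma$-boundary value problems. Reduction to the boundary}

Let $M=\TT^d\times[0,1]$, with coordinates $(x,y)$, and let $\Gamma\subset SL_d(\ZZ)$ act on the first factor.

\begin{definition}
Let $m\ge2$ be even. A \emph{boundary operator of order $m$} is a finite sum
$$
Bu=\sum c_{g\alpha j}\,U_g\,(-i\partial_x)^\alpha\,(\partial_y^ju)|_{y=0},\qquad c_{g\alpha j}\in\QQ(i),
$$
over $g\in G(\Gamma)$, $j\in\{0,1\}$ and $|\alpha|+j\le m$. The corresponding \emph{$\Gamma$-boundary value problem} is the operator
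$$
\cD_B:H^{m+1/2}(M)\longrightarrow H^{m-3/2}(M)\oplus H^m(\TT^d)\oplus L^2(\TT^d),\qquad
u\longmapsto(\Delta u,\,u|_{y=1},\,Bu).
$$
\end{definition}

Such a problem is specified by finitely many integers, so it can be the input of an algorithm. Put $\lambda(\xi)=|\xi|\coth|\xi|$, with $\lambda(0)=1$, and
\begin{equation}\label{eq-WB}
W_B=\sum c_{g\alpha j}\,U_g\,f_{\alpha j}(D),\qquad f_{\alpha j}(\xi)=\xi^\alpha(-\lambda(\xi))^j\langle\xi\rangle^{-m}.
\end{equation}
We call $\sigma(W_B)$ the \emph{boundary symbol} of the problem. Its invertibility is the Shapiro--Lopatinskii condition for the trajectory symbols.

\begin{lemma}\label{lem-red}
There is an isomorphism $\cD_0$, depending only on $d$ and $m$, such that
$$
\cD_B\cD_0^{-1}=\begin{pmatrix}1&0&0\\0&1&0\\ *&*&W_B\end{pmatrix}.
$$
In particular, $\cD_B$ and $W_B$ have isomorphic kernels and isomorphic cokernels.
\end{lemma}

\begin{proof}
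Take the Dirichlet problem $\cD_0u=(\Delta u,\,u|_{y=1},\,\langle D\rangle^mu|_{y=0})$. The harmonic function equal to $e_\xi$ at $y=0$ and to zero at $y=1$ has derivative $\partial_yu=-\lambda(\xi)e_\xi$ at $y=0$. This gives the lower right entry.
\end{proof}

\begin{lemma}\label{lem-dense}
The operators $W_B$, where $B$ ranges over the boundary operators of all even orders, are dense in $\cA(\Gamma)$.
\end{lemma}

\begin{proof}
Replacing $B$ by $B(1-\Delta_x)$ raises the order by two and does not change $W_B$. Hence the closure $\mathcal L$ of the set of these operators is a complex linear space. It is invariant under left multiplication by the $U_g$, so it suffices to show that $\cC\subset\mathcal L$.

The functions $\xi^\alpha\langle\xi\rangle^{-m}$ with $m$ even and $|\alpha|<m$ span a self-adjoint subalgebra of $c_0(\ZZ^d)$. It separates points and has no common zero. By the Stone--Weierstrass theorem, $c_0(\ZZ^d)\subset\mathcal L$. The limits at infinity of the functions $f_{\alpha j}$ with $|\alpha|+j=m$ span all polynomials on $S^{d-1}$: the even ones come from $j=0$ and the odd ones from $j=1$. Thus $\cC\subset\mathcal L$.
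\end{proof}

\section{Kazhdan projections}

The group $\Lambda=\ZZ^3\rtimes SL_3(\ZZ)$ and its finite direct powers have property (T) (see \cite[Sec.~1.7]{BHV}). We use this in the following form. For such a group, let $\mathsf z$ be the mean of the identity and the uniform average over a finite symmetric generating set. Then, in every unitary representation $\rho$, the powers $\rho(\mathsf z)^N$ converge \emph{in operator norm} to the orthogonal projection $p_\rho$ onto the invariant vectors. If $\rho$ is a permutation representation on $\ell^2(Y)$, then the range of $p_\rho$ is spanned by the indicator functions of the finite orbits in $Y$.

Given an Abelian group $A$ and $a\in A$, let $\Lambda$ act on $A^3$ by
\begin{equation}\label{eq-act}
(p,\gamma)\,u=\gamma u+pa,\qquad pa=(p_1a,p_2a,p_3a).
\end{equation}

\begin{lemma}\label{lem-orb}
If $a$ has infinite order, then \eqref{eq-act} has no finite orbits. If $a$ generates the torsion subgroup $A_{\rm tor}$, then $A_{\rm tor}^3$ is the only finite orbit.
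\end{lemma}

\begin{proof}
The first assertion is clear. If the orbit of $u$ is finite, then for $i\ne j$ the elements $u_i+Nu_j$, $N\in\ZZ$, form a finite set. So every $u_j$ is a torsion element. If $a$ generates $A_{\rm tor}$, then $A_{\rm tor}^3$ is finite and the translations act transitively on it.
\end{proof}

\begin{lemma}\label{lem-lin}
Write $\xi=(\xi',w)\in\ZZ^{d-3}\times\ZZ^3$, and let $l(\xi')$ be an affine function with integer coefficients. Then the indicator function of $\{l(\xi')=0,\ w=0\}$ belongs to $\cA(SL_d(\ZZ))$. If $l$ is linear, it is a norm limit of rational combinations of shifts $T_\gamma$.
\end{lemma}

\begin{proof}
Let $\Lambda$ act on $\ZZ^d$ by the affine maps $(\xi',w)\mapsto(\xi',\gamma w+l(\xi')p)$. They are linear if $l$ is linear. By Lemma~\ref{lem-orb}, the finite orbits are the single points with $l(\xi')=0$ and $w=0$. So the indicator function in question is $p_\rho$.
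\end{proof}

\section{Operator associated with a polynomial}

Fix $P\in\ZZ[z_1,\dots,z_n]$, and set
$$
N_P(k)=\#\{z\in\ZZ^n:P(z)=0,\ z_1=k\}\in\NN\cup\{\infty\},\qquad \NN=\{0,1,2,\dots\}.
$$
In this section $\cA=\cA(SL_d(\ZZ))$, where $d$ is specified below.

\paragraph{Frequency variables.}
Choose an even $r\ge2$ that bounds the degree of $P$ in each variable. Put
$$
I=I_0=\{0,\dots,r\}^n,\qquad I_j=\{\alpha\in I:\alpha_j<r\},\qquad \nu(z)=(z^\alpha)_{\alpha\in I}\in\ZZ^I .
$$
Let $\epsilon_1,\dots,\epsilon_n$ be the unit multi-indices. For $v\in\RR^I$, define $a_0(v)=b_0(v)=v$ and, for $1\le j\le n$,
$$
a_j(v)=(v_\alpha)_{\alpha\in I_j},\qquad a_j'(v)=(v_{\alpha+\epsilon_j})_{\alpha\in I_j},\qquad b_j(v)=a_j(v)+2a_j'(v).
$$
Then $b_j(\nu(z))=(2z_j+1)\,a_j(\nu(z))$ for $j\ge1$. Let $\widetilde P$ be the linear form with $\widetilde P(\nu(z))=P(z)$. Finally, set
$$
l_+(v)=\sum_{\alpha\in\{0,r\}^n}v_\alpha,\qquad \mu(v)=\min\{l_+(v),|b_0(v)|,\dots,|b_n(v)|\}.
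$$
We have $l_+(\nu(z))=\prod_j(1+z_j^r)$, and $|2z_j+1|\ge\max(1,|z_j|)$ for integer $z_j$. It follows that
\begin{equation}\label{eq-top}
\mu(t\nu(z))\ge\max_{\alpha\in I}|tz^\alpha|,\qquad z\in\ZZ^n,\quad t>0 .
\end{equation}

Our lattice $\ZZ^d$ has the coordinates
$$
\xi=(v,v',u_0,\dots,u_n,w),\qquad v,v'\in\ZZ^I,\quad u_j=(u_{j1},u_{j2},u_{j3})\in(\ZZ^{I_j})^3,\quad w\in\ZZ^3 .
$$
Let $x_1$ be the coordinate on $\TT^d$ dual to $v_{\epsilon_1}$. A \emph{sector} is a subset of $\ZZ^d$ obtained by fixing $(v,v',w)$.

Two groups act on $\ZZ^d$ by elements of $SL_d(\ZZ)$ and preserve each sector:
\begin{align*}
\Lambda^{n+1}&:\quad u_j\mapsto\gamma_ju_j+p_j\,a_j(v), &&(p_j,\gamma_j)\in\Lambda,\\
\Xi=(\ZZ^3)^{n+1}&:\quad u_j\mapsto u_j+q_j\,b_j(v'), &&q_j\in\ZZ^3 .
\end{align*}
The first action normalizes the second. The group $\Xi$ acts freely on the union of sectors $\Omega=\{\xi:\mu(v')>0\}$. Thus $\Lambda^{n+1}$ acts on $\Omega/\Xi$, and we denote its representation on $\ell^2(\Omega/\Xi)$ by $\rho$. The image of a sector in $\Omega/\Xi$ is
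\begin{equation}\label{eq-quot}
\prod_{j=0}^n\bigl(\ZZ^{I_j}/\ZZ\,b_j(v')\bigr)^3 ,
\end{equation}
and the $j$th copy of $\Lambda$ acts on the $j$th factor by \eqref{eq-act} with $a=a_j(v)$.

\paragraph{The cutoff function.}
Let $\varphi(\tau)=\max(0,1-|\tau|)^{1/2}$, so that $\sum_{q\in\ZZ}\varphi(\tau+q)^2=1$. On the cone $\mu(v')>0$, put
$$
\tau_{ji}(\xi)=\frac{\langle u_{ji},b_j(v')\rangle}{|b_j(v')|^2},\qquad c(\xi)=\prod_{j=0}^n\prod_{i=1}^3\varphi(\tau_{ji}(\xi)),
$$
and put $c=0$ elsewhere. An element $q\in\Xi$ adds $q_{ji}$ to $\tau_{ji}$. Therefore
$$
J:\ell^2(\Omega/\Xi)\longrightarrow\ell^2(\ZZ^d),\qquad (Jf)(\xi)=c(\xi)f(\Xi\xi)\quad(\xi\in\Omega),
$$
is an isometry; here $Jf=0$ outside $\Omega$. For $g\in\Lambda^{n+1}$, a direct computation gives
\begin{equation}\label{eq-JJ}
J\rho(g)J^*=\sum_{q\in\Xi}c\,U_{gq}\,c .
\end{equation}

For $z\in\ZZ^n$ and an integer $t\ge1$, put $N_0=t$ and $N_j=t|2z_j+1|$. Define $\psi_{z,t}\in\ell^2(\ZZ^d)$ as follows. It is supported at the points of the sector $(\nu(z),t\nu(z),0)$ at which $u_{ji}=p_{ji}\,a_j(\nu(z))$ with $p_{ji}\in\ZZ$, and its value at such a point is
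\begin{equation}\label{eq-psi}
\prod_{j=0}^n\prod_{i=1}^3N_j^{-1/2}\varphi(p_{ji}/N_j).
\end{equation}
Since $\sum_{p\in\ZZ}\varphi(p/N)^2=N$, these are unit vectors. They lie in different sectors, so they are orthonormal.

\begin{lemma}\label{lem-inv}
Consider a sector in $\Omega$ with $v_0=1$ and $w=0$, where $v_0$ is the coordinate with $\alpha=0$. If $(v,v')=(\nu(z),t\nu(z))$ for some $z\in\ZZ^n$ and some integer $t\ge1$, then $Jp_\rho J^*$ acts in this sector as the orthogonal projection onto $\psi_{z,t}$. Otherwise it acts as zero.
\end{lemma}

\begin{proof}
Suppose that \eqref{eq-quot} contains a finite orbit. By Lemma~\ref{lem-orb}, each $a_j(v)$ has finite order modulo $b_j(v')$. The vector $a_j(v)$ has a coordinate equal to $1$, so $b_j(v')$ is a nonzero integer multiple of $a_j(v)$.

For $j=0$ this says that $v'=tv$ with $t\in\ZZ\setminus0$. For $j\ge1$ it then says that $a_j'(v)$ is proportional to $a_j(v)$. Comparing the coordinates with $\alpha=0$, we obtain $a_j'(v)=z_ja_j(v)$, where $z_j=v_{\epsilon_j}$. Thus $v_{\alpha+\epsilon_j}=z_jv_\alpha$ for all $j$ and $\alpha\in I_j$, and $v=\nu(z)$. Since $l_+(v')>0$, we have $t>0$.

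Conversely, let $(v,v')=(\nu(z),t\nu(z))$. Then $b_j(v')=\pm N_ja_j(v)$, and $a_j(v)$ is a primitive vector. So $a_j(v)$ generates the torsion subgroup of $\ZZ^{I_j}/\ZZ b_j(v')$, which has order $N_j$. By Lemma~\ref{lem-orb}, there is exactly one finite orbit. The isometry $J$ takes its normalized indicator function to \eqref{eq-psi}.
\end{proof}

\begin{lemma}\label{lem-R}
The orthogonal projection $R$ onto the closed span of $\{\psi_{z,t}:P(z)=0,\ t\ge1\}$ belongs to $\cA$.
\end{lemma}

\begin{proof}
1. On the support of $\psi_{z,t}$ we have $|v|\le|v'|$, $|u_{ji}|\le|b_j(v')|\le3|v'|$ and $w=0$. By \eqref{eq-top}, there is an $\varepsilon>0$, depending only on $n$ and $r$, such that $\mu(v')\ge\varepsilon|\xi|$ on all these supports.

Choose a continuous $\kappa:\RR\to[0,1]$ equal to $0$ on $(-\infty,\varepsilon/2]$ and to $1$ on $[\varepsilon,\infty)$. Put $\theta(\xi)=\kappa(\mu(v')/|\xi|)$ and $\theta(0)=0$. Then $\theta\psi_{z,t}=\psi_{z,t}$. The product $\theta c$ is continuous on $\RR^d\setminus0$ and homogeneous of degree zero. Hence $\theta c\in\cC$.

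2. Fix $g=(p_j,\gamma_j)_j\in\Lambda^{n+1}$. By \eqref{eq-JJ},
$$
\theta J\rho(g)J^*\theta=\sum_{q\in\Xi}(\theta c)\,U_{gq}\,(\theta c).
$$
We claim that this sum is finite. If the term with index $q$ is nonzero, then $\theta c$ is nonzero at some $\xi$ and at $gq\xi$. The vectors $\tau_j=(\tau_{j1},\tau_{j2},\tau_{j3})$ satisfy
$$
\tau_j(gq\xi)=\gamma_j\bigl(\tau_j(\xi)+q_j\bigr)+p_j\,\frac{\langle a_j(v),b_j(v')\rangle}{|b_j(v')|^2}.
$$
The entries of $\tau_j(\xi)$ and $\tau_j(gq\xi)$ lie in $(-1,1)$. The last fraction has absolute value at most $|\xi|/\mu(v')\le2/\varepsilon$. So $q$ is bounded in terms of $g$, which proves the claim.

Thus $\theta J\rho(g)J^*\theta\in\cA$. Since $p_\rho$ is a norm limit of linear combinations of the $\rho(g)$, we obtain $\theta Jp_\rho J^*\theta\in\cA$.

3. Let $L$ be the indicator function of $\{v_0=1,\ \widetilde P(v)=0,\ w=0\}$. It is a product of two projections from Lemma~\ref{lem-lin}, so $L\in\cA$. All factors in the product $L\,\theta Jp_\rho J^*\theta$ preserve the sectors. By Lemma~\ref{lem-inv} and step~1, this product is equal to $R$.
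\end{proof}

\paragraph{The backward shift.}
We now move along the parameter $t$.

\begin{prop}\label{prop-main}
There is an $F\in\cA$ with $\|F\|\le2$ and an orthogonal projection $E$, which is a norm limit of rational combinations of shifts, such that the operators
$$
V_k=1+e^{ikx_1}Ee^{-ikx_1}F,\qquad k\in\ZZ,
$$
satisfy $V_kV_k^*=1$ and $\dim\ker V_k=N_P(k)$.
\end{prop}

\begin{proof}
1. Let $g_0\in SL_d(\ZZ)$ replace $v'$ by $v'-v$ and leave the other coordinates unchanged. Put $X=RU_{g_0}R\in\cA$. The vector $U_{g_0}\psi_{z,t}$ lies in the sector $(\nu(z),(t-1)\nu(z),0)$. Hence, if $P(z)=0$,
$$
X\psi_{z,1}=0,\qquad X\psi_{z,t}=s_{z,t}\psi_{z,t-1}\quad(t\ge2).
$$
Writing $N_j'=N_j(t-1)/t$, we find from \eqref{eq-psi} that
$$
s_{z,t}=\prod_{j=0}^n\Bigl((N_jN_j')^{-1/2}\sum_{p\in\ZZ}\varphi(p/N_j)\,\varphi(p/N_j')\Bigr)^3 .
$$
Since $\varphi(p/N_j)\ge\varphi(p/N_j')$, each bracket is at least $(N_j'/N_j)^{1/2}\ge2^{-1/2}$. So the spectrum of $X^*X$ lies in $\{0\}\cup[8^{-n-1},1]$. Consequently, the partial isometry $S$ in the polar decomposition of $X$ belongs to $\cA$. It satisfies $S=RSR$, $S\psi_{z,1}=0$ and $S\psi_{z,t}=\psi_{z,t-1}$ for $t\ge2$.

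2. Put $F=S-R$, and let $E$ be the indicator function of $\{v_{\epsilon_1}=0,\ w=0\}$. By Lemma~\ref{lem-lin}, $E$ is a limit of the required kind. The operator $e^{ikx_1}Ee^{-ikx_1}$ is the indicator function of $\{v_{\epsilon_1}=k,\ w=0\}$. It fixes $\psi_{z,t}$ if $z_1=k$ and annihilates it otherwise.

Thus, for each $z$ with $P(z)=0$ and $z_1=k$, the operator $V_k$ is the backward shift on the closed span of $\psi_{z,1},\psi_{z,2},\dots$. It is the identity on the orthogonal complement of all these spans. Both assertions follow.
\end{proof}

\section{Index theorem}

\begin{theorem}[index theorem]\label{th-main}
For every $P\in\ZZ[z_1,\dots,z_n]$ there exist an integer $d$, a free subgroup $\Gamma\subset SL_d(\ZZ)$ of rank two, a boundary operator $B$ of even order $m$, and a finite sum $C=\sum_{\gamma\in\Gamma}c_\gamma T_\gamma$ with $c_\gamma\in\QQ$, with the following property. For every $k\in\ZZ$, let
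$$
B_ku=(1-\Delta_x)^{m/2}u|_{y=0}+e^{ikx_1}Ce^{-ikx_1}Bu,\qquad \cD_k=\cD_{B_k}.
$$
Then
\begin{enumerate}
\item the boundary symbol satisfies $\|\sigma(W_{B_k})-1\|_r\le1/2$;
\item $\cD_k$ is surjective and has a right inverse whose norm is bounded independently of $k$;
\item $\dim\ker\cD_k=N_P(k)$.
\end{enumerate}
In particular, $\cD_k$ is Fredholm if and only if $N_P(k)<\infty$, and then
$$
\ind\cD_k=\#\{z\in\ZZ^n:P(z)=0,\ z_1=k\}.
$$
\end{theorem}

By the first assertion, the boundary symbol of $\cD_k$ is joined to that of the Dirichlet problem by a line segment of invertible symbols. So any topological index that depends only on the homotopy class of the trajectory symbols vanishes on all the $\cD_k$.

\begin{theorem}[unsolvability]\label{th-und}
\leavevmode
\begin{enumerate}
\item There is a family as in Theorem~\ref{th-main} in which every $\cD_k$ is Fredholm, and for $k\in\NN$ we have $\ind\cD_k=0$ if and only if the $k$th Turing machine does not halt on the empty input. The function $k\mapsto\ind\cD_k$ is not computable and is not bounded by any computable function.
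\item There is a family as in Theorem~\ref{th-main} for which $\{k\in\NN:\cD_k\text{ is Fredholm}\}$ is $\Sigma^0_2$-complete. In particular, neither this set nor its complement is recursively enumerable.
\end{enumerate}
\end{theorem}

By the second assertion, no ellipticity condition that can be confirmed by a finite computation, whenever it holds, is equivalent to the Fredholm property. By Lemma~\ref{lem-red}, both theorems also apply to the operators $W_{B_k}$, which are pseudodifferential operators with shifts on the closed manifold $\TT^d$.

Amenable groups behave differently.

\begin{theorem}\label{th-amen}
There is an algorithm which, given a boundary operator $B$ whose shifts generate an amenable group, halts if and only if $\cD_B$ is Fredholm, and in that case outputs $\ind\cD_B$.
\end{theorem}

\section{Finite-fold representations}

To keep all the problems $\cD_k$ Fredholm, we need Diophantine equations with finitely many solutions for each value of the parameter.

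\begin{definition}
A set $\mathcal S\subset\ZZ^p$ is \emph{finite-fold} if there is an integer polynomial $P(a,z)$ such that, for every $a\in\ZZ^p$, the equation $P(a,z)=0$ has finitely many integer solutions $z$, and has at least one if and only if $a\in\mathcal S$.
\end{definition}

\begin{prop}\label{prop-ff}
Every recursively enumerable subset of $\NN^p$ is finite-fold.
\end{prop}

This statement is Matiyasevich's finite-fold conjecture (see~\cite{Mat10}). The proof below uses the quadratic growth of heights on an elliptic curve of rank one. This device is familiar from work on Hilbert's tenth problem over other rings, for example~\cite{Poo}. We also have a recollection, for which we can give no reference, of its use for the finite-fold problem itself. We therefore claim no priority for Proposition~\ref{prop-ff}, and we prove it in full. Theorem~\ref{th-main} does not depend on it.

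\begin{proof}
1. Finite-fold sets are closed under intersections and unions. If $P_1(a,z)$ and $P_2(a,z')$ define two such sets, use $P_1^2+P_2^2$ and $(P_1^2+|z'|^2)(P_2^2+|z|^2)$, respectively. They are also closed under coordinate projections that have finite fibers on the set.

Inequalities are finite-fold by the four squares theorem. Hence so are Boolean combinations of polynomial equations and inequalities. Congruences with nonzero modulus are finite-fold, since the quotient is unique. So is the condition that $p/q$, $q\ge1$, be in lowest terms: it says that $ps\equiv1\pmod q$ for some $0\le s<q$.

By a theorem of Matiyasevich~\cite{Mat74} (see also~\cite{JoMa}), for every recursively enumerable $\mathcal S\subset\NN^p$ there is an integer polynomial $P$ such that the equation
$$
P(a,z_1,\dots,z_q,2^{z_1},\dots,2^{z_q})=0
$$
has exactly one solution $z\in\NN^q$ for $a\in\mathcal S$ and none for $a\in\NN^p\setminus\mathcal S$. So it suffices to show that the graph $\{(k,2^k):k\in\NN\}$ is finite-fold.

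2. We recall two facts. First, for $a\ge2$ the solutions in $\NN^2$ of $X^2-(a^2-1)Y^2=1$ are the pairs $(X_j,Y_j)$ given by $X_j+Y_j\sqrt{a^2-1}=(a+\sqrt{a^2-1})^j$, $j\in\NN$. They satisfy (see \cite[Sec.~2]{Dav})
\begin{equation}\label{eq-pell}
a^j\le X_j\le(2a)^j,\qquad Y_j\equiv j\pmod{a-1},\qquad X_j-(a-2)Y_j\equiv2^j\pmod{4a-5}.
\end{equation}

Second, the group of rational points of the elliptic curve $y^2+y=x^3-x$ is infinite cyclic, with generator $Q_0=(0,0)$ (curve 37A in~\cite{Cre}). For an affine rational point $Q$ with $x(Q)=p/q$ in lowest terms, let $H(Q)=\max(|p|,|q|)$. By \cite[Theorem VIII.9.3]{Sil}, there is an $h>0$ such that
$$
\log H(nQ_0)=hn^2+O(1),\qquad n\in\ZZ\setminus0 .
$$

3. Fix an integer $s$ with $hs\ge1$ and a large integer $a_0$. Consider the following conditions on integers $k,y,a,X,Y$ and on affine rational points $Q,Q'$, whose coordinates are written in lowest terms:
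\begin{enumerate}
\item[(i)] $Q'=Q+sQ_0$;
\item[(ii)] $aH(Q)\le H(Q')<(a+1)H(Q)$ and $a\ge a_0$;
\item[(iii)] $X^2-(a^2-1)Y^2=1$, $X,Y\ge0$, and $X\le H(Q)\le X^3$;
\item[(iv)] $Y\equiv k\pmod{a-1}$ and $0\le k<a-1$;
\item[(v)] $X-(a-2)Y\equiv y\pmod{4a-5}$ and $0\le y<4a-5$.
\end{enumerate}
By step~1 and the addition formulas on the curve, these conditions define a finite-fold set.

Suppose that they hold, with $Q=nQ_0$ and $(X,Y)=(X_j,Y_j)$. By (i),
$$
\log\bigl(H(Q')/H(Q)\bigr)=2hsn+O(1).
$$
So (ii) forces $n$ to be positive and as large as we please, provided $a_0$ is large, and it gives $\log a=2hsn+O(1)$. By \eqref{eq-pell}, $\log X=j(2hsn+O(1))$. Hence (iii) implies
$$
n/(7s)\le j\le n
$$
if $a_0$ is large. Since $hs\ge1$, we also have $n<a-1$ and $2^n<4a-5$. Now (iv) and \eqref{eq-pell} give $k=j$, and (v) gives $y=2^k$. Moreover, $n\le7sk$. So for each $(k,y)$ there are only finitely many choices of $Q$, and therefore of $Q',a,X,Y$.

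Conversely, let $k$ be large. Take $n=4sk$, define $Q'$ and $a$ by (i) and (ii), and take $j=k$ and $y=2^k$. Then $\log X\sim8hs^2k^2$ and $\log H(Q)\sim16hs^2k^2$ as $k\to\infty$. So all five conditions hold.

Thus the projection to the $(k,y)$-plane is finite-fold. It is contained in the graph of $2^k$ and omits only finitely many of its points. We add these points by step~1.
\end{proof}

\section{Proof of the index theorem}

\begin{proof}[Proof of Theorem~\ref{th-main}]
1. Apply Proposition~\ref{prop-main}, and denote the dimension that occurs there by $d_0$. The group $SL_{d_0}(\ZZ)$ is generated by two elements, an elementary matrix and a signed cyclic permutation matrix. Take a free subgroup $\Phi\subset SL_2(\ZZ)$ of rank two and a surjection $\pi:\Phi\to SL_{d_0}(\ZZ)$.

Put $d=d_0+2$, and write the frequencies as $(\xi,\eta)\in\ZZ^{d_0}\times\ZZ^2$. Let $\Gamma\subset SL_d(\ZZ)$ be the group that acts on frequencies by the matrices $\operatorname{diag}(\pi(\gamma),\gamma)$, $\gamma\in\Phi$. It is free of rank two.

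The kernel of $\pi$ is a nontrivial normal subgroup of $\Phi$, so it contains a free subgroup $\Phi'$ of rank two. Let $\mathsf M$ be the average of the four shifts corresponding to the free generators of $\Phi'$ and their inverses. By Kesten's theorem~\cite{Kes},
\begin{equation}\label{eq-kes}
\|\sigma(\mathsf M)\|_r=\sqrt3/2 .
\end{equation}
On the subspace $\{\eta=0\}$ we have $\mathsf M=1$. The stabilizers in $\Phi'$ of points with $\eta\ne0$ are cyclic. So the representation of $\Phi'$ on the complementary subspace is weakly contained in the regular representation, and there $\|\mathsf M\|\le\sqrt3/2$. Thus $\mathsf M^N$ converges in norm to the projection $\Pi$ onto $\{\eta=0\}$.

2. For an operator $A$ on $\ell^2(\ZZ^{d_0})$, let $\widehat A$ be equal to $A$ on $\{\eta=0\}$ and to zero on the complement. Every $g\in G(SL_{d_0}(\ZZ))$ is the restriction of some $\tilde g\in G(\Gamma)$ preserving $\{\eta=0\}$, and $\tilde g$ is linear if $g$ is. Every continuous function $f$ on the compactification of $\ZZ^{d_0}$ extends to some $\tilde f\in\cC$. Then
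$$
\widehat{U_gf}=\Pi\,U_{\tilde g}\tilde f .
$$
It follows that $\widehat F\in\cA(\Gamma)$, and that $\widehat E$ is a norm limit of rational combinations of the $T_\gamma$, $\gamma\in\Gamma$. The operators
$$
V_k'=1+e^{ikx_1}\widehat Ee^{-ikx_1}\widehat F=V_k\oplus1
$$
satisfy $V_k'V_k'^{\,*}=1$ and $\dim\ker V_k'=N_P(k)$.

3. By Lemma~\ref{lem-dense}, there is a boundary operator $B$ with $\|W_B-\widehat F\|\le1/8$. Choose a rational combination of shifts $C'$ with $\|C'-\widehat E\|\le1/8$, and put $C=\mathsf M^NC'$. Since $\mathsf M\widehat E=\widehat E$ and $\|\mathsf M\|\le1$, we have $\|C-\widehat E\|\le1/8$ for every $N$. By \eqref{eq-kes}, we can fix $N$ so that $\|\sigma(C)\|_r\,\|\sigma(W_B)\|_r\le1/2$.

By \eqref{eq-WB},
$$
W_{B_k}=1+e^{ikx_1}Ce^{-ikx_1}W_B .
$$
This proves the first assertion, since $\sigma(e^{ikx_1})$ is unitary. Moreover,
\begin{equation}\label{eq-close}
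\|W_{B_k}-V_k'\|\le\tfrac18\bigl(2+\tfrac18\bigr)+\tfrac18<\tfrac12\qquad\text{for all }k .
\end{equation}

4. By \eqref{eq-close}, the operator $W_{B_k}V_k'^{\,*}$ is invertible, and its inverse has norm at most $2$. So $W_{B_k}$ maps the range of the isometry $V_k'^{\,*}$ bijectively onto $L^2(\TT^d)$. Hence $W_{B_k}$ has a right inverse of norm at most $2$, and its kernel is a complement to this range. Therefore
$$
\dim\ker W_{B_k}=\dim\ker V_k'=N_P(k).
$$
The operators $B_k$ are uniformly bounded from $H^{m+1/2}(M)$ to $L^2(\TT^d)$. So Lemma~\ref{lem-red} gives the remaining assertions.
\end{proof}

Step~4 also applies after any perturbation of $W_{B_k}$ of norm less than $1/2$. Thus the index formula is stable under small changes of the coefficients, uniformly in $k$.

\begin{proof}[Proof of Theorem~\ref{th-und}]
Let $\mathcal S\subset\NN^2$ be recursively enumerable, and put $\mathcal S_k=\{s:(k,s)\in\mathcal S\}$. By Proposition~\ref{prop-ff}, $\mathcal S$ has a finite-fold representation $P(k,s,z)=0$. Count the integer solutions $(s,z)$ for fixed $k$. Then $N_P(k)\ge\#\mathcal S_k$. Moreover, $N_P(k)$ is zero exactly when $\mathcal S_k$ is empty, and it is finite exactly when $\mathcal S_k$ is finite. Apply Theorem~\ref{th-main} to $P$.

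1. Let $(k,s)\in\mathcal S$ mean that the $k$th machine halts on the empty input and takes at least $s$ steps to do so. Every $\mathcal S_k$ is finite, so every $\cD_k$ is Fredholm. The index is zero if the machine does not halt, and it exceeds the running time otherwise. A computable bound for the index would therefore solve the halting problem.

2. Let $\mathcal S_k$ be the $k$th recursively enumerable set. The set of $k$ for which $\mathcal S_k$ is finite is $\Sigma_2^0$-complete~\cite[Ch.~14]{Rog}.
\end{proof}

\section{Amenable groups}

\begin{proof}[Proof of Theorem~\ref{th-amen}]
1. Let $\Gamma$ be generated by the shifts in $B$. The group $G=G(\Gamma)$ is amenable. Let $\cC_0$ be the $\QQ(i)$-algebra generated by $1$, the indicator functions of points, and the components of $g\xi/\langle g\xi\rangle$ for $g\in G$. It is countable, $G$-invariant and dense in $\cC$. For each of its elements we can compute the values and a modulus of continuity on $\ZZ^d\cup S^{d-1}$.

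Let $\mathcal P$ be the algebra of finite sums $A=\sum U_gf_g$ with $f_g\in\cC_0$. From \eqref{eq-WB} we can write down a $W\in\mathcal P$ that differs from $W_B$ by a compact operator. By Lemma~\ref{lem-red}, it suffices to treat $W$.

2. Denote by $\|A\|_*$ the norm of $A\in\mathcal P$ in $\cC\rtimes G$. By amenability, $\|A\|\le\|A\|_*=\sup_{\xi\in\ZZ^d}\|A_\xi\|$. Here $A_\xi$ acts on $\ell^2(G)$, with $U_g$ acting by left translation and $f$ by multiplication by the function $h\mapsto f(h\xi)$.

We claim that $\|A\|_*$ is computable. Given $\delta>0$, we find by search a finite set $Y\subset G$ with $|Y\cap g^{-1}Y|\ge(1-\delta)|Y|$ for all $g$ that occur in $A$. We have
$$
|Y|^{-1}\sum_{h\in G}1_{Yh}A_\xi1_{Yh}=\sum_g\frac{|Y\cap g^{-1}Y|}{|Y|}\,(U_gf_g)_\xi .
$$
The left side is a compression of $\bigoplus_h1_{Yh}A_\xi1_{Yh}$, and the summand with index $h$ is unitarily equivalent to $1_YA_{h\xi}1_Y$. Hence
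$$
0\le\|A\|_*-\sup_\xi\|1_YA_\xi1_Y\|\le\delta\sum_g\sup|f_g| .
$$
The finite matrix $1_YA_\xi1_Y$ has entries in $\cC_0$ as functions of $\xi$. So the supremum of its norm is computable, which proves the claim.

3. The algorithm searches for $R\in\mathcal P$ and for the indicator function $K$ of a finite subset of $\ZZ^d$ such that
$$
A_1=(1-RW)(1-K),\qquad A_2=(1-K)(1-WR)
$$
satisfy $\|A_1\|_*<1/2$ and $\|A_2\|_*<1/2$.

If $W$ is Fredholm, then by Theorem~\ref{th-AL} it is invertible in
$$
C(S^*\TT^d)\rtimes\Gamma=(\cC\rtimes G)/(c_0(\ZZ^d)\rtimes G).
$$
The functions $K$ form an approximate unit of the ideal, so the search succeeds.

4. Suppose that the search succeeds. Put $R_1=(1-A_1)^{-1}R$ and $R_2=R(1-A_2)^{-1}$. Then
$$
1-R_1W=(1-A_1)^{-1}(1-RW)K,\qquad 1-WR_2=K(1-WR)(1-A_2)^{-1}
$$
have finite rank. So $W$ is Fredholm. The operator
$$
1-WR_1=(1-WR_1)(1-WR_2)+W(1-R_1W)R_2
$$
also has finite rank, and $\ind W=\Tr(1-R_1W)-\Tr(1-WR_1)$. By cyclicity of the trace, this is a sum of three terms $\pm\Tr(KZK)$. Each $Z$ is built from elements of $\mathcal P$ and Neumann series with ratio less than $1/2$. So these terms can be computed with total error less than $1/2$, which determines the index.
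\end{proof}

\end{document}
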